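\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\II}{\mathrm{II}}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Seifert fibrations and the Milnor conjecture]{Seifert fibrations
and the Milnor conjecture in dimensions four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a complete $4$-manifold of positive Ricci curvature with
fundamental group $\Z[1/2]/\Z$. Thus, Milnor's conjecture on the finite
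generation of the fundamental group holds in dimension $n$ if and only if
$n\leq 3$. In each dimension $n\geq 5$ we realise all subgroups of $\Q/\Z$
and all subgroups of~$\Q$, the latter with universal cover~$\R^n$.
The $4$-dimensional construction alternates between two Seifert fibrations
of the lens space $S^2\times S^1$.
\end{abstract}

\maketitle

\section{Introduction}
In 1968, Milnor~\cite{miln68} conjectured that a complete Riemannian
$n$-manifold of non-negative Ricci curvature has a finitely generated
fundamental group.

This is true for $n=2$ by the work of Cohn-Vossen~\cite{cohn35}. For $n=3$
it was proved by Schoen and Yau~\cite{scya82} in the case of positive Ricci
curvature, and by Liu~\cite{liu13} in general; see also~\cite{pan20}.
In all dimensions it holds for manifolds of euclidean volume growth
\cite{ande90,li86} or small linear diameter growth~\cite{sorm00},
and Wilking~\cite{wilk00} reduced the conjecture to abelian groups.
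Bru\`e, Naber and Semola disproved it by realising every subgroup of
$\Q/\Z$, first in dimension seven~\cite{bns25} and then in
dimension six~\cite{bns23}.

Their work leaves open the dimensions four and five, and we are not aware
of a later solution in either of them. Nor do we know of an earlier
counterexample, in any dimension, with torsion-free fundamental group.

In this paper we deal with both questions. We construct complete
$n$-manifolds of positive Ricci curvature whose fundamental group is
\begin{enumerate}
\item[(i)] the Pr\"ufer group $\Z[1/2]/\Z$, for $n=4$;
\item[(ii)] any given subgroup of $\Q/\Z$, for each $n\geq 5$;
\item[(iii)] any given subgroup of $\Q$, for each $n\geq 5$.
\end{enumerate}
Parts (i) and (ii) are Theorem~\ref{thm:torsion}. They decide Milnor's
conjecture in the remaining dimensions. Part (iii) is
Theorem~\ref{thm:rational}; here the universal cover is diffeomorphic
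to~$\R^n$.

Our starting point is the theme of Geiges and Lange~\cite{gela18}: one and
the same lens space carries many Seifert fibrations, and these can be
compared inside a linear model. We use this for $L(0,1)=S^2\times S^1$.
There is a $4$-dimensional cobordism, fibred by circles, from the product
fibration of $S^2\times S^1$ to a fibration with two singular fibres of
multiplicity two. Attaching this cobordism to a manifold adjoins a square
root of the fibre class to the fundamental group. Since the new boundary is
again $S^2\times S^1$, we may go back to the product fibration and repeat the
process. The task is to perform both steps with positive Ricci curvature.

The general scheme, in which one assembles several copies of the previous
stage and then untwists a group action, is that of~\cite{bns25,bns23}.
There, the untwisting takes place on cross-sections $S^3\times S^3$ or
$S^3\times S^2$ of positive Ricci curvature. Our cross-sections have a flat
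direction, and the untwisting (Section~\ref{section:change}) leaves us with
a boundary that is only very slightly convex. What saves the induction is
that the next cobordism can be attached no matter how small this
convexity is (Section~\ref{section:cobordism}). For that purpose we adapt
Perelman's construction~\cite{pere97} of a sphere with holes along a thin
axis, with necks as in the work of Colding and Naber~\cite{cona13}.
Replacing $S^1\times D^3$ by $D^2\times S^2$ in positive Ricci curvature
goes back to Sha and Yang~\cite{shya91}, and the shrinking circle used
for (iii) to Nabonnand~\cite{nabo80}.

Sections~\ref{section:topology} and~\ref{section:ricci} contain the
topological and the Riemannian background, respectively. Apart from standard
curvature formulae, all the curvature statements we need are proved here.

\section{Seifert fibrations and cobordisms}
\label{section:topology}
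Throughout, $d\geq 2$ is an integer, and the manifolds to be constructed
have dimension $n=d+2$.

\subsection{Twisted products}
\label{subsection:twisted}
Write the points of the unit sphere $S^d\subset\R^{d-1}\times\C$ as
$(x,y\rme^{\rmi\varphi})$ with $y\geq 0$. The round metric is
$g_++y^2d\varphi^2$, where $g_+$ denotes the round metric on the hemisphere
$\{(x,y)\in S^{d-1}\colon y\geq 0\}$.

For constants $\rho,h>0$ and $\psi\in\R$, let $Y(\rho,h,\psi)$ be the
manifold $S^d\times\R/\Z$ with the metric
\[ \rho^2\bigl(g_++y^2(d\varphi+\psi\,dt)^2\bigr)+h^2dt^2.\]
The substitution $\varphi'=\varphi+\psi t$ identifies this with the mapping
torus, over a circle of length~$h$, of the rotation through the angle $\psi$
of a round sphere of radius~$\rho$. By a \emph{rotation} we always mean one
that turns a $2$-plane and fixes its orthogonal complement. In particular,
$Y(\rho,h,\psi)$ is locally a Riemannian product. The line orthogonal to the
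spheres is spanned by $\partial_t-\psi\partial_\varphi$; we call it the
\emph{circle direction}.

\begin{rem}
By \cite[Proposition~4.6]{gela18}, the Seifert fibrations of $S^2\times S^1$
are the $M\bigl(0;(\alpha,\beta),(\alpha,-\beta)\bigr)$ with $\alpha>0$ and
$\beta\geq 0$ coprime. For $d=2$, the circle direction defines the product
fibration if $\psi=0$, and the fibration $M\bigl(0;(m,1),(m,-1)\bigr)$ if
$\psi=2\pi/m$. So we can pass from one to the other by varying~$\psi$.
\end{rem}

\subsection{The cobordisms}
Let $\iota$ be the rotation of the ball $D^{d+1}$ through $2\pi/m$, where
$m\geq 1$. Remove from the interior of $D^{d+1}$ a collection of $m$ open
round balls with disjoint closures that are cyclically permuted by~$\iota$.
The resulting manifold $N_m$ is simply connected. Its mapping torus
\[ W_m=(N_m\times\R)\big/\bigl((w,t+1)\sim(\iota w,t)\bigr)\]
has an inner boundary $\partial_-W_m$ and an outer boundary $\partial_+W_m$.
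Both are copies of $S^d\times S^1$. The circle factor of $\partial_+W_m$
generates $\pi_1(W_m)\cong\Z$, and that of $\partial_-W_m$ represents $m$
times this generator.

\subsection{The fundamental group}
\label{subsection:group}
Let $M_0$ be either $S^d\times D^2$ or $D^{d+1}\times S^1$. Given a sequence
$m_1,m_2,\ldots$ of natural numbers, set
\[ M_j=M_{j-1}\cup W_{m_j},\qquad M=\bigcup_j M_j,\qquad K_j=m_1\cdots m_j.\]
Here $\partial M_{j-1}$ is glued to $\partial_-W_{m_j}$ by any diffeomorphism
that respects the projections $S^d\times S^1\rightarrow S^1$. Later we shall
insert collars between the pieces, which does not affect the topology.

\begin{lem}
\label{lem:group}
Let $\Lambda=\bigcup_jK_j^{-1}\Z\subset\Q$.

(i) If $M_0=S^d\times D^2$, then $\pi_1(M)\cong\Lambda/\Z$.

(ii) If $M_0=D^{d+1}\times S^1$, then $\pi_1(M)\cong\Lambda$, and for
$n\geq 5$ the universal cover of $M$ is diffeomorphic to~$\R^n$.
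\end{lem}

\begin{proof}
Let $c_j$ be the class of the circle factor of $\partial M_j$. By induction
and van Kampen's theorem, $\pi_1(M_j)$ is generated by~$c_j$, which has order
$K_j$ in case (i) and infinite order in case~(ii), and
$c_{j-1}=c_j^{m_j}$. Now send $c_j$ to $1/K_j$ and pass to the direct limit.

In case (ii), each $M_j$ is a topological ball bundle over the circle.
Indeed, if this holds for $M_{j-1}$, then the projection of $W_{m_j}$ to the
circle extends over~$M_j$, and the fibre is $N_{m_j}$ with its holes filled
by balls. Since $\pi_1(M_j)$ injects into $\pi_1(M)$, the universal cover of
$M$ is an increasing union of open subsets homeomorphic to~$\R^n$. Such a
union is homeomorphic to $\R^n$ by~\cite{brow61}, and for $n\geq 5$ the
smooth structure of $\R^n$ is unique~\cite{stal62}.
\end{proof}

Every subgroup of $\Q$ containing $\Z$ is an increasing union of cyclic
groups, so it arises as $\Lambda$ for some sequence~$(m_j)$. Hence the lemma
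accounts for all subgroups of $\Q/\Z$ and, up to isomorphism, for all
non-trivial subgroups of~$\Q$.

\section{Positive Ricci curvature}
\label{section:ricci}
The second fundamental form $\II$ of a boundary is taken with respect to the
outer normal, so that $\II>0$ for a euclidean ball. Inequalities such as
$\II>a$ or $\Ric>a$ refer to the eigenvalues. On a boundary $Y(\rho,h,\psi)$
we write $(a,b)$ for the symmetric form with eigenvalue $a$ along the spheres
and eigenvalue $b$ in the circle direction.

\subsection{Curvature formulae}
We use two standard sets of formulae, cf.~\cite[Chapter~9]{bess87}.
First, let $A>0$ be a function and $\omega$ a $1$-form on a Riemannian
manifold $(Z,g)$, and put $\Omega=d\omega$. In an orthonormal frame with
$e_0=A^{-1}\partial_\varphi$, the metric $g+A^2(d\varphi+\omega)^2$ has
\begin{equation}
\label{eqn:circle}
\begin{aligned}
\Ric_{ij}&=(\Ric_g)_{ij}-A^{-1}(\Hess A)_{ij}
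           -\tfrac12A^2\Omega_{il}\Omega_{jl},\\
\Ric_{00}&=-A^{-1}\Delta A+\tfrac14A^2\Omega_{ij}\Omega_{ij},\\
\Ric_{0i}&=\tfrac12A^{-2}\nabla_j(A^3\Omega_{ij}).
\end{aligned}
\end{equation}
For $\omega=0$ these are the formulae for a warped product.

Secondly, consider a metric $dr^2+g_r$, and let
$S=\frac12g_r^{-1}\partial_rg_r$ be the shape operator of the slices.
For $X$ tangent to a slice we have
\begin{equation}
\label{eqn:slices}
\begin{aligned}
\Ric(\partial_r,\partial_r)&=-\tr\partial_rS-\tr S^2,\\
\Ric(\partial_r,X)&=(\dv S-d\tr S)(X),\\
\Ric(X,X)&=\Ric_{g_r}(X,X)-g_r\bigl((\partial_rS+(\tr S)S)X,X\bigr).
\end{aligned}
\end{equation}

\subsection{Gluing}
The next lemma is due to Perelman~\cite{pere97}. We give a proof because
we need to know that symmetries are preserved.

\begin{lem}
\label{lem:glue}
Let two compact manifolds with $\Ric>0$ be glued by an isometry between
boundary components, and suppose that the sum $J$ of the two second
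fundamental forms is positive definite. Then the metric can be changed, in an
arbitrarily small neighbourhood of the gluing hypersurface, into a smooth
metric with $\Ric>0$. Isometries of the union that preserve the two pieces
remain isometries.
\end{lem}

\begin{proof}
In normal coordinates the metric is $ds^2+g_s$, where $g_s$ is continuous, and
smooth for $s\leq 0$ and for $s\geq 0$. At $s=0$, the derivative
$\partial_sg_s$ jumps by $-2J$. Let $\eta_\varepsilon$ be an even mollifier
supported in $[-\varepsilon,\varepsilon]$ and non-increasing in~$|s|$.
Replace $g_s$ by its convolution with $\eta_\varepsilon$ in the variable~$s$.
For $|s|\geq\varepsilon$ this changes the $2$-jet by $O(\varepsilon)$. So we
can return to the original metric by means of a fixed cut-off function of~$s$,
and we need only consider $|s|\leq\varepsilon$.

Put $\theta=\int_{-\infty}^s\eta_\varepsilon$. Up to $O(\varepsilon)$, the
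$2$-jet of the new metric is the convex combination, with weights $1-\theta$
and~$\theta$, of the one-sided $2$-jets at $s=0$, except that the second
$s$-derivative contains the additional term $-2\eta_\varepsilon(s)J$.
The Ricci tensor is linear in the second and quadratic in the first
derivatives. With $\Ric_\pm$ denoting its one-sided values at $s=0$, the new
Ricci tensor is therefore
\[ (1-\theta)\Ric_-+\theta\Ric_+
+\eta_\varepsilon(s)\bigl(J+(\tr J)\,ds^2+O(\varepsilon)\bigr)
+O\bigl(\theta(1-\theta)\bigr)+O(\varepsilon).\]
The monotonicity of $\eta_\varepsilon$ gives
$\theta(1-\theta)\leq\varepsilon\eta_\varepsilon(s)$, so this tensor is
positive definite for small~$\varepsilon$. The construction commutes with
isometries.
\end{proof}

\subsection{Necks}
The cross-section of a cone can be deformed slowly, at almost no cost in
convexity, as long as its volume is kept fixed. This principle is taken from
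\cite{pere97} and~\cite{cona13}.

\begin{lem}
\label{lem:neck}
Let $0<\kappa'<\kappa$, and let $g_s$, $s\in[0,1]$, be a smooth family of
metrics on $S^d$ of equal volume with $\Ric_{g_s}>(d-1)\kappa^2$. Then there
is a metric with $\Ric>0$ on $[0,1]\times S^d$ such that
\begin{enumerate}
\item[(i)] the inner boundary is isometric to $g_0$ and has $\II\geq-\kappa$;
\item[(ii)] the outer boundary is isometric to $L^2g_1$ for some $L>0$ and has
$\II>\kappa'/L$.
\end{enumerate}
The construction is equivariant under common isometries of the~$g_s$.
\end{lem}

\begin{proof}
We may assume that the family is constant near $s=0$ and $s=1$. We may also
assume that all $g_s$ have the same volume form. For this we use Moser's
trick: solve $\Delta_{g_s}f_s=-\frac12\tr_{g_s}\partial_sg_s$, and pull back
$g_s$ by the flow of $\nabla f_s$. This flow is equivariant.

For small $c>0$ put $\sigma=c^{3/2}$, and consider
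\[ dr^2+\rho(r)^2g_{s(r)},\qquad \rho=(\kappa r)^{1-\sigma},\qquad
s=c\log(\kappa r),\qquad 1\leq\kappa r\leq\rme^{1/c}.\]
Then $\rho''<0$ and $\rho'<\kappa$, and both $\rho'$ and $\rho/r$ converge
uniformly to $\kappa$ as $c\rightarrow 0$. This gives (i) and~(ii).

The shape operator is $S=(\rho'/\rho)\,\mathrm{id}+B$, where $B$ is
trace-free, $B=O(c/r)$, and $\partial_rB$ and $\dv B$ are $O(c/r^2)$.
By~(\ref{eqn:slices}), for unit vectors $X$ tangent to the slices,
\begin{align*}
r^2\Ric(\partial_r,\partial_r)&=d\sigma(1-\sigma)+O(c^2),\\
r^2\Ric(\partial_r,X)&=O(c),\\
r^2\Ric(X,X)&\geq(r/\rho)^2\bigl(\min\Ric_{g_s}-(d-1)\kappa^2\bigr)+O(c).
\end{align*}
The last expression has a positive lower bound as $c\rightarrow 0$. Since
$c^2=o(\sigma)$, the Ricci tensor is positive definite for small~$c$.
\end{proof}

\section{Metrics on the cobordisms}
\label{section:cobordism}
\subsection{The model metrics}
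\label{subsection:model}
Fix $\delta\in(0,1)$. For $\mu\geq 0$ we define, in the notation of
Section~\ref{subsection:twisted},
\[ \gamma_\mu=g_++F^2d\varphi^2,\qquad F=F_\mu(y)=y(1+\mu^2y^2)^{-\delta/2}.\]
We use this definition both on $S^d$ and on $S^{d+1}$. The metric
$\gamma_\mu$ is smooth and depends smoothly on~$\mu$, since $y^2d\varphi$ is a
smooth form and $(F^2-y^2)/y^4$ is a smooth function of $(\mu,y^2)$. The
metric $\gamma_0$ is round, and $\vol(\gamma_\mu)$ decreases to zero as
$\mu\rightarrow\infty$.

With the abbreviations
\[ q=\frac{\mu^2y^2}{1+\mu^2y^2}\in[0,1),\qquad p=1-\delta q,\qquad
P=p+2(1-q)\]
we have $y\,\partial_yq=2q(1-q)$, and hence
$y\,\partial_yF=pF$ and $y^2\partial_y^2F=-\delta qPF$. On the hemisphere,
$\Hess y=-yg_+$. It follows that
\begin{equation}
\label{eqn:hess}
-F^{-1}\Hess F=p\,g_++\delta qP\,y^{-2}dy^2\geq(1-\delta)g_+.
\end{equation}
The curvature operator of the warped product $\gamma_\mu$ is the direct sum
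of that of $g_+$ and the form~(\ref{eqn:hess}). So $\gamma_\mu$ has sectional
curvature at least $1-\delta$.

Let $o\in S^{d+1}$ be a point on the \emph{axis} $\{y=0\}$, and let $B(o,R)$
be the ball of radius $R<\pi/2$ about $o$ in the round metric. Along the
great circles issuing from~$o$, the function $y$ is proportional to the sine
of the distance from~$o$. Moreover, $F_\mu(cy)=cF_{c\mu}(y)$. With respect
to~$\gamma_\mu$, the boundary of $B(o,R)$ is therefore isometric to
\begin{equation}
\label{eqn:sphere}
\bigl(S^d,\ \sin^2\!R\cdot\gamma_{\mu\sin R}\bigr),
\end{equation}
and its principal curvatures are $\cot R$ and, in the $\varphi$-direction,
$p\cot R$. Thus
\begin{equation}
\label{eqn:II}
(1-\delta)\cot R\leq\II\leq\cot R.
\end{equation}

\subsection{A ball with holes}
The point of the following proposition is that $\nu$ may be arbitrarily small.

\begin{prop}
\label{prop:holes}
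Suppose that $d=m=2$, or that $d\geq 3$ and $m\geq 1$. For each $\nu>0$ there
is an $\iota$-invariant metric with $\Ric>0$ on $N_m$ such that
\begin{enumerate}
\item[(i)] each inner boundary component is a round unit sphere with
$\II>-\nu$;
\item[(ii)] the outer boundary is a round sphere with $\II>0$, on which
$\iota$ acts as a rotation through $2\pi/m$.
\end{enumerate}
\end{prop}

\begin{proof}
We work in $S^{d+1}\subset\R^d\times\C$, with coordinates
$(x_1,\ldots,x_d,z)$. As our ball $D^{d+1}$ we take $B(o,\pi/4)$, where
$o=(1,0,\ldots,0)$. For $d\geq 3$, let $\iota$ be the rotation of the
$(x_2,x_3)$-plane through $2\pi/m$. For $d=m=2$, let
\[ \iota(x_1,x_2,z)=(x_1,-x_2,\overline{z}),\]
which is a rotation through~$\pi$. In both cases, $\iota$ fixes $o$ and
preserves the axis and all the metrics~$\gamma_\mu$. Also, there is an
$\iota$-orbit of $m$ distinct points $o_1,\ldots,o_m$ on the axis close
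to~$o$. Choose $R>0$ such that the closed balls $B(o_i,R)$ are disjoint and
lie in the interior of $B(o,\pi/4)$. Then choose $\delta$ and $\kappa>0$ with
\[ \cos^2R<\kappa^2<1-\delta.\]
Remove the open balls $B(o_i,R)$ from $\bigl(B(o,\pi/4),\gamma_\mu\bigr)$.
We are going to attach a neck to each boundary component.

Put $\mu'=\mu\sin R$, and consider on $S^d$ the metrics
\[ g_s=c_s^2\gamma_{s\mu'},\qquad
c_s=\bigl(\vol(\gamma_{\mu'})/\vol(\gamma_{s\mu'})\bigr)^{1/d}\leq 1.\]
They have equal volume and sectional curvature at least $1-\delta>\kappa^2$.
The metric $g_0$ is round of radius~$c_0$, and $c_0\rightarrow 0$ as
$\mu\rightarrow\infty$. We fix $\mu$ such that $\kappa c_0<\nu$.

Apply Lemma~\ref{lem:neck} with $\kappa'=\cos R$, and multiply lengths in the
neck by $(\sin R)/L$. Its outer boundary is then isometric
to~(\ref{eqn:sphere}) and has $\II>\cot R$. By (\ref{eqn:II}) and
Lemma~\ref{lem:glue}, we can glue this neck into the hole about~$o_1$, and we
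transport the result to the other holes by the powers of~$\iota$. Each new
boundary component is a round sphere, and the product of its radius and its
second fundamental form is at least $-\kappa c_0>-\nu$.

The boundary of $B(o,\pi/4)$ is of the form (\ref{eqn:sphere}) as well, with
$\II\geq 1-\delta$. By letting the parameter of the model metric decrease to
zero and normalising the volume, we connect its metric to a round one through
$\iota$-invariant metrics of positive curvature. Apply Lemma~\ref{lem:neck}
to this family, with a sufficiently small constant in place of~$\kappa$, and
attach the resulting neck equivariantly by Lemma~\ref{lem:glue}. This
gives~(ii). Finally, rescale the whole manifold to obtain~(i).
\end{proof}

\subsection{The mapping torus}
Let $g$ be a metric on $N_m$ as in Proposition~\ref{prop:holes}, and write
$\rho_0$ for the radius of its outer boundary.

\begin{prop}
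\label{prop:W}
Let one of the two boundary components of $W_m$ and a number $a>0$ be given.
Then there is a family of metrics with $\Ric>0$ on $W_m$, parametrised by
$\ell>0$, with the following properties.
\begin{enumerate}
\item[(i)] $\partial_-W_m=Y(1,\ell,0)$, and
$\partial_+W_m=Y(\rho_0,h_0,2\pi/m)$ for some $h_0>0$.
\item[(ii)] Along the spheres, $\II$ equals the second fundamental form of
$(N_m,g)$.
\item[(iii)] The circle direction is principal. The corresponding principal
curvature is independent of~$\ell$, less than $a$ in absolute value, and
positive on the given boundary component.
\end{enumerate}
\end{prop}

\begin{proof}
Let $v$ be the harmonic function on $N_m$ that equals $0$ on the inner and
$1$ on the outer boundary. By the Hopf lemma, its outer normal derivative
$\partial_{\mathbf n}v$ is negative on the inner and positive on the outer
boundary. Let $w$ be the solution of $\Delta w=-1$ with zero boundary values.
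Both functions are $\iota$-invariant. For a suitable sign and a small $c>0$,
the function $u=\pm v+cw$ satisfies $\Delta u<0$, and
$\partial_{\mathbf n}u>0$ on the part of $\partial N_m$ that corresponds to
the given boundary component.

The metric
\[ g+(\ell/m)^2(1+\varepsilon u)^2dt^2\]
on $N_m\times\R$ descends to $W_m$ and satisfies (i) and~(ii).
By~(\ref{eqn:circle}), its Ricci tensor is the direct sum of
\[ \Ric_g-\frac{\varepsilon\Hess u}{1+\varepsilon u}\qquad\text{and}\qquad
-\frac{\varepsilon\Delta u}{1+\varepsilon u}.\]
The principal curvature in the circle direction is
$\varepsilon\,\partial_{\mathbf n}u/(1+\varepsilon u)$. None of these
expressions involves~$\ell$, and any sufficiently small $\varepsilon>0$
will do.
\end{proof}

\section{Changing the fibration}
\label{section:change}
We now construct collars that lead from a twisted product
$Y(\rho_0,h_0,\psi_0)$ to an untwisted one. The twist can be removed cheaply
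once the $\varphi$-circles are much shorter than the $t$-circle. We shall
reach this situation in two ways: by letting the $t$-circle grow, or by
shrinking the $\varphi$-circles.

\subsection{The curvature of the collars}
Fix $b,\delta\in(0,1)$ and $\beta\in\R$. On
$[r_0,\infty)\times S^d\times\R/\Z$ we consider the metrics
\begin{equation}
\label{eqn:G}
G_\psi=dr^2+\rho^2g_++A^2\bigl(d\varphi+\psi(r)\,dt\bigr)^2+h^2dt^2,
\end{equation}
where
\[ \rho=\rho_0(r/r_0)^b,\qquad h=h_0(r/r_0)^\beta,\qquad
A=\rho\,F_{\mu(r)}(y),\]
and $\mu\geq 0$ and $\psi$ are smooth functions. These metrics are smooth
along $\{y=0\}$, since $\gamma_\mu$ and $\partial_\varphi$ are. Where
$\mu\equiv 0$ and $\psi$ is constant, the slice at $r$ is $Y(\rho,h,\psi)$,
and its second fundamental form with respect to $\partial_r$ is
\begin{equation}
\label{eqn:ends}
(b/r,\ \beta/r).
\end{equation}

A dot will denote the derivative $r\partial_r$ with respect to $\log r$.
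Where $\mu>0$ we set $k=\delta\dot\mu/\mu$. With $q$ as in
Section~\ref{subsection:model}, define
\begin{align*}
E_1&=db(1-b)+\beta(1-\beta)+q\bigl(\dot k+(2b-1)k-k^2/\delta\bigr),\\
E_2&=\beta(1-\beta-db+kq).
\end{align*}
On intervals where $\mu\equiv 0$, all terms containing $q$ are to be read as
zero. In our applications, $\mu$ vanishes identically or is positive on a
single open interval.

\begin{lem}
\label{lem:untwisted}
Suppose that $|kq|$, $k^2q$ and $|\dot kq|$ are at most~$1$, and that
$E_1,E_2\geq c>0$. If $r_0/\rho_0$ exceeds a constant depending only on
$d,b,\beta,\delta$ and~$c$, then $G_0$ has $\Ric\geq c/r^2$.
\end{lem}

\begin{proof}
By continuity we may assume $y>0$, and that $\mu$ is either positive or
identically zero near the point in question. We have
$\dot F=-kqF$ and $\dot q=(2k/\delta)q(1-q)$. From these identities and
$y\,\partial_yF=pF$ we find
\begin{gather*}
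\alpha:=\dot A/A=b-kq,\qquad y\,\partial_y\dot F=-kqPF,\\
-r^2A^{-1}\partial_r^2A=\alpha(1-\alpha)+\dot kq+(2k^2/\delta)q(1-q).
\end{gather*}

Regard $G_0$ as a doubly warped product over the base metric
$g_Z=dr^2+\rho^2g_+$. By~(\ref{eqn:circle}), applied twice, the unit vectors
$e_\varphi$ and $e_t$ along the two circles are eigenvectors of the Ricci
tensor, with
\begin{align*}
\Ric(e_t,e_t)&=-\frac{\Delta h}{h}-\frac{\langle\nabla A,\nabla h\rangle}{Ah}
=\frac{E_2}{r^2},\\
\Ric(e_\varphi,e_\varphi)&=-\frac{\Delta A}{A}
-\frac{\langle\nabla A,\nabla h\rangle}{Ah}
\geq\frac{(d-1)(1-\delta)}{\rho^2}+O(r^{-2}).
\end{align*}
The inequality follows from~(\ref{eqn:hess}). Here and below, the implied
constants depend only on $d,b,\beta,\delta$.

On the base directions, the Ricci tensor equals
$\Ric_{g_Z}-A^{-1}\Hess A-h^{-1}\Hess h$. Let $X$ be tangent to the
hemisphere, write $|X|$ for its length with respect to~$g_+$, and put
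$\zeta=dy(X)/y$. Using (\ref{eqn:hess}) and
$\Hess A(\partial_r,X)=\rho\,\partial_r\partial_yF\,dy(X)$, we obtain
\begin{align*}
\Ric(r\partial_r,r\partial_r)&=(d-1)b(1-b)+\beta(1-\beta)
  -r^2A^{-1}\partial_r^2A,\\
\Ric(r\partial_r,X)&=kqP\zeta,\\
\Ric(X,X)&=\bigl(d-2+p+O(\rho^2/r^2)\bigr)|X|^2+\delta qP\zeta^2.
\end{align*}
Now
\begin{align*}
\alpha(1-\alpha)&=b(1-b)+(2b-1)kq-k^2q^2,\\
k^2qP/\delta&=k^2q/\delta-k^2q^2+(2k^2/\delta)q(1-q),
\end{align*}
so that $\Ric(r\partial_r,r\partial_r)=E_1+k^2qP/\delta$. For
$V=\xi r\partial_r+X$ we can therefore complete the square:
\[ \Ric(V,V)=E_1\xi^2+\delta qP\bigl(\zeta+k\xi/\delta\bigr)^2
+\bigl(d-2+p+O(\rho^2/r^2)\bigr)|X|^2.\]
Since $p\geq 1-\delta$, $\rho/r\leq\rho_0/r_0$ and
$G_0(V,V)=r^2\xi^2+\rho^2|X|^2$, the lemma follows.
\end{proof}

Fix a smooth function $\chi\colon\R\rightarrow[0,1]$ with $\chi=1$ on
$(-\infty,0]$ and $\chi=0$ on $[1,\infty)$.

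\begin{lem}
\label{lem:twist}
In the situation of Lemma~\ref{lem:untwisted}, let
$\psi(r)=\psi_0\chi\bigl(\log(r/r_1)\bigr)$ with $r_1>r_0$. There is an
$\varepsilon>0$, depending only on $d,b,\beta,c$ and~$\psi_0$, such that
$G_\psi$ has $\Ric>0$ provided that $A/h\leq\varepsilon$ for
$r_1\leq r\leq\rme r_1$.
\end{lem}

\begin{proof}
Apply (\ref{eqn:circle}) with $\omega=\psi\,dt$, and put $T=A\psi'/h$. In
corresponding orthonormal frames, the Ricci tensors of $G_\psi$ and $G_0$
differ only by $\pm T^2/2$ in three diagonal entries, and by
\[ \pm\frac{\partial_r(\rho^{d-1}A^2T)}{2\rho^{d-1}A^2}\]
in the $(\varphi,t)$-entry. These terms vanish outside $[r_1,\rme r_1]$. On
that interval they are $O(\varepsilon/r^2)$, because $\dot\psi$, $\ddot\psi$
and $\dot A/A$ are bounded.
\end{proof}

\subsection{A growing circle}
The first type of collar exists for all $d\geq 2$.

\begin{prop}
\label{prop:grow}
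Let $\rho_0,h_0,a>0$ and $\psi_0$ be given. There is a metric with $\Ric>0$
on a collar $[r_0,r_2]\times S^d\times S^1$ whose inner boundary is
$Y(\rho_0,h_0,\psi_0)$ with $\II>-a$, and whose outer boundary is an untwisted
product $Y(\rho_2,h_2,0)$ with $\II>0$. The width of the collar can be made
arbitrarily large.
\end{prop}

\begin{proof}
Take $\mu\equiv 0$, $b=1/(4d)$ and $\beta=1/2$. Then $E_1\geq 1/4$ and
$E_2=1/8$. Choose $r_0>1/a$ so large that Lemma~\ref{lem:untwisted} applies.
Since $b<\beta$, we have $A/h\leq\rho/h\rightarrow 0$ as
$r\rightarrow\infty$, so Lemma~\ref{lem:twist} applies for large~$r_1$.
By~(\ref{eqn:ends}), any $r_2>\rme r_1$ will do.
\end{proof}

\subsection{A shrinking circle}
The second type of collar requires $d\geq 3$. It will be essential that $r_0$
can be chosen before~$h_0$.

\begin{prop}
\label{prop:shrink}
Let $d\geq 3$. There is a constant $C=C(d)\geq 1$ such that, for
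$r_0\geq C\rho_0$ and arbitrary $h_0,\psi_0$, there is a metric with $\Ric>0$
on a collar $[r_0,r_2]\times S^d\times S^1$ with the following properties.
\begin{enumerate}
\item[(i)] The inner boundary is $Y(\rho_0,h_0,\psi_0)$, and
$\II=r_0^{-1}(-3/5,\,1/20)$.
\item[(ii)] The outer boundary is $Y(\rho_2,h_2,0)$ with $\rho_2\leq r_2$, and
$\II=r_2^{-1}(3/5,\,-1/20)$.
\end{enumerate}
The width of the collar can be made arbitrarily large.
\end{prop}

\begin{proof}
Take $b=3/5$, $\beta=-1/20$ and $\delta=3/4$. We shall choose $\mu$ subject to
\begin{equation}
\label{eqn:conditions}
|kq|\leq\tfrac23,\qquad k^2q\leq 1,\qquad |\dot kq|\leq 1,\qquad
q\bigl(\dot k+\tfrac15k-\tfrac43k^2\bigr)\geq-\tfrac12.
\end{equation}
These conditions imply
\[ E_1\geq\tfrac{18}{25}-\tfrac{21}{400}-\tfrac12>\tfrac16,\qquad
E_2\geq\tfrac1{20}\bigl(\tfrac95-\tfrac23-\tfrac{21}{20}\bigr)
=\tfrac1{240}.\]
So Lemma~\ref{lem:untwisted} applies with $c=1/240$, and this determines~$C$.

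The conditions (\ref{eqn:conditions}) hold in each of the following
situations.
\begin{enumerate}
\item[(1)] $\mu\leq 1$, and $|\dot\mu|$ and $|\ddot\mu|$ are small. Indeed,
$q\leq\mu^2$ gives $|kq|\leq|\dot\mu|$, $k^2q\leq\dot\mu^2$ and
$|\dot kq|\leq|\ddot\mu|+\dot\mu^2$.
\item[(2)] $-1/3\leq k\leq 2/3$ and $|\dot k|\leq 1/30$. Indeed, on this
range $k/5-4k^2/3\geq-62/135$, and $62/135+1/30<1/2$.
\end{enumerate}

We start with $\mu\equiv 0$ near $r_0$, and let $\mu$ rise as in (1) until it
is constant equal to~$1$. Next we raise $k$ from $0$ to $2/3$ as in~(2), and
keep it at that value. As long as $k=2/3$, the function $\mu^\delta$ is a
constant multiple of $r^{2/3}$. Since $F\leq\mu^{-\delta}$, we then have
\[ A/h\leq\mathrm{const}\cdot r^{3/5-2/3+1/20}
=\mathrm{const}\cdot r^{-1/60}.\]
Hence, if we keep $k=2/3$ for long enough, we reach an interval
$[r_1,\rme r_1]$ on which Lemma~\ref{lem:twist} allows us to change $\psi$
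from $\psi_0$ to~$0$.

After that, we let $k$ become negative and return to zero as in~(2), in such
a way that $\mu$ comes back to the value~$1$. Finally, we lower $\mu$ to $0$
as in~(1), and keep it there. For any large~$r_2$, the properties (i) and (ii)
follow from (\ref{eqn:ends}) and $\rho/r\leq\rho_0/r_0\leq 1$.
\end{proof}

\section{The examples}
\label{section:examples}
We construct metrics on the manifolds $M_j$ of
Section~\ref{subsection:group} by induction. The metric on $M_j$ will agree
with that on $M_{j-1}$ outside an arbitrarily thin neighbourhood of
$\partial M_{j-1}$, so in the limit we obtain a smooth metric on~$M$. Within
an inductive step we rescale freely; it is understood that the original scale
is restored at the end of the step. Each step ends with a collar of
arbitrarily large width. We choose this width such that a part of width at
least~$1$, in the original scale, is never modified. A path that leaves every
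compact subset of $M$ has to cross infinitely many of these collars, so $M$
will be complete.

\subsection{Torsion groups}

\begin{thm}
\label{thm:torsion}
Let $n=4$ and $\Gamma=\Z[1/2]/\Z$, or let $n\geq 5$ and $\Gamma$ be any
subgroup of~$\Q/\Z$. Then there is a complete Riemannian $n$-manifold of
positive Ricci curvature with fundamental group~$\Gamma$.
\end{thm}

\begin{proof}
Choose $(m_j)$ such that $\Lambda/\Z=\Gamma$ in Lemma~\ref{lem:group}; for
$n=4$ take all $m_j$ equal to~$2$. Our inductive hypothesis is that $M_j$ has
$\Ric>0$, and that its boundary is an untwisted product with $\II>0$.

On $M_0=S^d\times D^2$ we take the metric
\[ dr^2+(2\pi\sin r)^2dt^2+(1-\varepsilon\cos r)^2\gamma_0,\qquad
0\leq r\leq\pi/4.\]
For $\varepsilon=0$ this is a domain in the product $S^d\times S^2$ of unit
spheres. For small $\varepsilon>0$ it has $\Ric>0$ and $\II>0$.

Given $M_{j-1}$, rescale it such that $\partial M_{j-1}=Y(1,\ell,0)$, and
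choose $\nu>0$ with $\II>\nu$. Apply Proposition~\ref{prop:holes} with this
$\nu$ and $m=m_j$. Then apply Proposition~\ref{prop:W} with $a=\nu$, with the
given~$\ell$, and with $\partial_+W_m$ as the distinguished boundary
component. The resulting metric on $W_m$ has $\II>-\nu$ on
$\partial_-W_m=Y(1,\ell,0)$, and $\II>0$ on
$\partial_+W_m=Y(\rho_0,h_0,2\pi/m)$.

By Lemma~\ref{lem:glue} we can attach $W_m$ to $M_{j-1}$, and then a collar
from Proposition~\ref{prop:grow} to $\partial_+W_m$. The new boundary is an
untwisted product with $\II>0$. This completes the induction, and
Lemma~\ref{lem:group}~(i) gives $\pi_1(M)\cong\Gamma$.
\end{proof}

The group $\Z[1/2]/\Z$ is infinite, and each of its finitely generated
subgroups is finite. So Milnor's conjecture fails in every dimension
$n\geq 4$.

\subsection{Torsion-free groups}
Now let $d\geq 3$. This time the boundaries will be slightly concave in the
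circle direction. We consider compact manifolds with $\Ric>0$ that satisfy
\begin{equation}
\label{eqn:star}
\text{the boundary is $Y(\rho_*,h_*,0)$ with $\rho_*\leq 1$, and
$\II>(3/4,\,-1/8)$.}
\end{equation}
The next lemma says that the concavity can be made negligible, while a
definite amount of convexity along the spheres is retained.

\begin{lem}
\label{lem:cone}
Suppose that (\ref{eqn:star}) holds, and put $\nu=\rho_*/2$. For each
$\eta>0$ one can attach a collar, preserving $\Ric>0$, such that after
rescaling the new boundary is $Y(1,\ell,0)$ for some $\ell>0$ and has
$\II>(\nu,-\eta)$.
\end{lem}

\begin{proof}
For $r\geq 1$ consider the metric $dr^2+\rho^2\gamma_0+h^2dt^2$ with
\[ \rho=\rho_*(r+\sqrt{r})/2,\qquad h=h_*(3+r^{-1/2})/4.\]
By~(\ref{eqn:slices}), the eigenvalues of its Ricci tensor are
\[ -d\,\frac{\rho''}{\rho}-\frac{h''}{h},\qquad
-\frac{(\rho^dh')'}{\rho^dh},\qquad
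(d-1)\frac{1-\rho'^2}{\rho^2}-\frac{\rho''}{\rho}-\frac{\rho'h'}{\rho h}.\]
The first is positive because $-\rho''/\rho\geq r^{-5/2}/8$ and
$h''/h<r^{-5/2}/4$. The second is positive because $\rho^dh'$ is a negative
multiple of $r^{(d-3)/2}(1+\sqrt{r})^d$. The third is positive because
$0<\rho'\leq 3/4$, $\rho''<0$ and $h'<0$.

At $r=1$ we have $(\rho'/\rho,h'/h)=(3/4,-1/8)$, so the collar can be attached
by Lemma~\ref{lem:glue}. Cut it off at a large value of~$r$, and divide
lengths by~$\rho(r)$. The new boundary then has $\II=(\rho',\rho h'/h)$, where
$\rho'>\nu$ and $\rho h'/h=O(r^{-1/2})$.
\end{proof}

\begin{thm}
\label{thm:rational}
Let $n\geq 5$, and let $\Gamma$ be any subgroup of~$\Q$. Then there is a
complete Riemannian $n$-manifold of positive Ricci curvature with fundamental
group $\Gamma$ whose universal cover is diffeomorphic to~$\R^n$.
\end{thm}

\begin{proof}
For the trivial group take a paraboloid. Otherwise, choose $(m_j)$ such that
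$\Lambda\cong\Gamma$ in Lemma~\ref{lem:group}. Our inductive hypothesis is
that $M_j$ has $\Ric>0$ and satisfies (\ref{eqn:star}) after rescaling.

On $M_0=D^{d+1}\times S^1$ we take the metric
\[ dr^2+\sin^2\!r\cdot\gamma_0+(1+\varepsilon\cos r)^2dt^2,\qquad
0\leq r\leq\pi/4.\]
The function $\cos r$ is strictly superharmonic on this spherical cap.
So, for small $\varepsilon>0$, the metric has $\Ric>0$ by~(\ref{eqn:circle}),
and it satisfies~(\ref{eqn:star}).

Given $M_{j-1}$, put $m=m_j$ and make the following choices, in this order.
\begin{enumerate}
\item[(1)] Let $\nu$ be as in Lemma~\ref{lem:cone}. Choose a metric on $N_m$
by Proposition~\ref{prop:holes}, and let $\rho_0$ be the radius of its outer
boundary.
\item[(2)] Choose $r_0\geq C\rho_0$, with $C$ as in
Proposition~\ref{prop:shrink}, such that this outer boundary has
$\II>3/(5r_0)$.
\item[(3)] Apply Proposition~\ref{prop:W} with $a=1/(20r_0)$ and with
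$\partial_-W_m$ as the distinguished boundary component. There is then an
$\eta>0$ such that, for all~$\ell$,
\[ \II>(-\nu,\eta)\ \text{on}\ \partial_-W_m,\qquad
\II>r_0^{-1}(3/5,\,-1/20)\ \text{on}\ \partial_+W_m.\]
\item[(4)] Apply Lemma~\ref{lem:cone} to $M_{j-1}$ with this~$\eta$. This
determines~$\ell$, and with it $\partial_+W_m=Y(\rho_0,h_0,2\pi/m)$.
\end{enumerate}
By the two inequalities in (3) and Lemma~\ref{lem:glue}, we can attach $W_m$
to the manifold obtained in~(4), and then the collar of
Proposition~\ref{prop:shrink} to $\partial_+W_m$. If we divide lengths
by~$2r_2$, the new boundary is an untwisted product with spheres of radius at
most $1/2$ and with $\II=(6/5,-1/10)$. So it satisfies~(\ref{eqn:star}).
This completes the induction, and the theorem follows from
Lemma~\ref{lem:group}~(ii).
\end{proof}

\begin{rem}
For $n=4$ the construction is restricted in two places. The axis in the proof
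of Proposition~\ref{prop:holes} is then a curve, so a rotation can interchange
two holes on it, but it cannot permute three or more of them cyclically. Also,
the estimate for $E_2$ in Proposition~\ref{prop:shrink} uses $d\geq 3$.
We do not know whether $\Z[1/3]/\Z$, or a non-cyclic subgroup of~$\Q$, is the
fundamental group of a complete $4$-manifold of non-negative Ricci curvature.
\end{rem}

\end{document}
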